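# $v_1$-exponents for the $K(n)$-local unstable homotopy groups of spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every prime $p$, every $n\ge2$ and every sphere $S^r$, a single power of $v_1$ annihilates the mod $p$ homotopy groups of $L_{K(n)}\Phi_nS^r$, where $\Phi_n$ is the Bousfield–Kuhn functor. This was known for $S^3$ when $n=2$ and $p\ge5$, by a calculation of Wang. The main step is to show that Frobenius is bijective on the cohomology of the Morava stabilizer group with coefficients in $E_{n*}/p$, up to $v_1$-torsion whose exponent does not depend on the internal degree.

## Introduction

Let $p$ be a prime, let $\Phi_n$ be the Bousfield–Kuhn functor from pointed spaces to spectra, and write $\Phi=L_{K(n)}\Phi_n$. The groups $\pi_*\Phi X$ are the $K(n)$-local form of the $v_n$-periodic homotopy groups of $X$. Let $M(p)$ be the mod $p$ Moore spectrum and $v$ its Adams self-map, which induces multiplication by $v_1$ (by $v_1^4$ if $p=2$) in $BP$-homology. We say that a spectrum $Y$ has a *$v_1$-exponent* if one power of $v$ annihilates $\pi_*(Y\wedge M(p))$ in all degrees. This is a condition on homotopy groups; the map $1\wedge v$ need not be nilpotent.

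At odd primes, $p^m$ kills the $p$-torsion in $\pi_*S^{2m+1}$, by the work of Cohen, Moore and Neisendorfer [4]. The problem of finding an analogue for $v_1$ appears in Hovey's list [12]. Wang [23] computed $\pi_*\Phi S^3$ for $n=2$ and $p\ge5$, found that $v_1^2$ acts trivially, and suggested that finite exponents of this kind are a general unstable phenomenon (see also Heuts [10, Problem (B)]). His result has no stable counterpart, since the $\beta$-family gives $v_1$-torsion of arbitrarily large order. It is also invisible in Morava $E$-theory: at height two the $E$-homology of $\Phi S^3$ is a nonzero free $E_*/p$-module (see Zhu [25]). We know of no earlier result for $n\ge3$.

We prove that **$\Phi S^r$ has a $v_1$-exponent for all primes $p$, all $n\ge2$ and all $r\ge1$** (Theorem 6.2). The proof gives existence only, and it concerns the $K(n)$-local groups; see Section 7.

Write $E=E_n$, and let $S_n\subset G_n$ be the Morava stabilizer group and its extension by the Galois group. After $u_1$ is inverted, the mod $p$ $E$-homology of $\Phi S^r$ is built from cokernels of Frobenius (Sections 5 and 6). The problem is therefore to show that, up to a bounded power of $v_1$, every class in $H^*(G_n,E_{pt}/p)$ is represented by the $p$-th power of a cocycle. At height two one sees this in explicit Bockstein calculations, where long $v_1$-towers come from $p$-th powers with small corrections; see Miller, Ravenel and Wilson [16] and, for a maximal torus, Devinatz [5, Proposition 3.6]. We prove it at all heights (Theorem 4.2 and Corollary 5.2).

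The difficulty is uniformity, both in $t$ and near the locus of height at least two. We cover the ordinary locus of Lubin–Tate space by regions indexed by the building of $GL_{n-1}(\mathbb Q_p)$, and use isogenies to move each region to one of finitely many models. Multiplication by an almost invariant $p^j$-th power removes the dependence on $t$. A finiteness theorem on the models then shows that, after taking roots, the relevant cocycles have values in one finite set.

Several ingredients come from elsewhere. The covering is a characteristic $p$ version of Fargues' cell decomposition [8], and the finiteness rests on Scholze [20, 21] and Scholze and Weinstein [22]. The Fargues–Fontaine curve is applied to height strata by Barthel et al. [1] and in the proof that $\pi_*L_{K(n)}S^0$ has finite type [17]. The latter also uses the splitting of Frobenius on the ordinary locus, and absorbs fixed denominators by taking $p$-th powers. Its finiteness theorem treats one internal degree at a time, and we do not use it.

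All group cohomology is continuous. We often use the following remark: a map of first quadrant spectral sequences which vanishes on some page raises the filtration of the abutment, so a composite of $i+1$ such maps vanishes in total degree $i$.

## 1. The Lubin–Tate tower over the ordinary locus

Fix $n\ge2$, and put $d=n-1$, $q=p^n$ and $k=\mathbb F_q$. Let
$$R=\pi_0E/p=k[[u_1,\dots,u_d]],\qquad A=R[u_1^{-1}],\qquad \omega=\pi_2E/p=Ru^{-1},$$
and let $\mathfrak m$ be the maximal ideal of $R$. The element $v_1=u_1u^{1-p}$ of $\omega^{p-1}$ is invariant. The universal deformation $F$ of the Honda law $\mathbb H$ has
$$[p](x)=u_1x^p+_F\cdots+_Fu_dx^{p^d}+_Fx^q .$$
Let $\mathbb G$ be its $p$-divisible group over $\operatorname{Spec}R$. Over $A$ it is an extension of an étale group of height $d$ by a multiplicative group $\mathbb G^0$ of height one.

Throughout, $G$ is a congruence subgroup $1+p^e\operatorname{End}(\mathbb H)$ of $S_n$ with $e\ge2$, to be fixed in Section 4. It is a uniform pro-$p$ group of cohomological dimension $n^2$, and its cohomology with finite coefficients is finite [14]. Put $T=\mathbb Z_p^d$, $V=\mathbb Q_p^d$ and $K=GL(T)$, and let $K_m\subset K$ be the congruence subgroup of level $p^m$.

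The ring classifying Drinfeld level $p^m$ structures is regular, with the coordinates of the $n$ basic points as parameters [7, §4]. Let $R_m$ be its quotient by the last parameter. This is a power series ring over $k$ in $d$ variables, finite and flat over $R$. It carries the universal homomorphism $w\mapsto x_m(w)$ from $T/p^mT$ to the points of $F$ such that
$$[p^m](x)=\text{unit}\cdot\prod_{w\in T/p^mT}(x-x_m(w))^{p^m}.\tag{1.1}$$
We have $[p]x_{m+1}(w)=x_m(w)$, and $G\times K$ acts on the tower.

Over $A$, equation (1.1) says that $x_m$ maps isomorphically to the étale quotient of $\mathbb G[p^m]$. Let $A_m$ be the Galois extension of $A$, with group $K/K_m$, which trivializes this quotient. Then $R_m[u_1^{-1}]$ is a torsor over $A_m$ under $\mathbb G^0[p^m]^d$. It has degree $p^{md}$, and its $p^m$-th powers lie in $A_m$. Comparing degrees and using normality gives $R_m[u_1^{-1}]=A_m^{1/p^m}$. Thus $R_m'=R_m^{p^m}$ is the normalization of $R$ in $A_m$; it is regular, hence free over $R$. Set
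$$\mathbb A=\bigcup A_m,\qquad \mathbb B=\bigcup R_m[u_1^{-1}],$$
so that $\mathbb B$ is the perfection of $\mathbb A$.

The group $\mathbb G^0[p]^d$ is linearly reductive. Projection to its invariants is a $(G\times K)$-equivariant retraction $A_1^{1/p}\to A_1$, and this restricts to an $A$-linear retraction $\psi\colon A^{1/p}\to A$. Extend $\psi$ linearly to $\mathbb A^{1/p}=\mathbb A\otimes_AA^{1/p}$. Its conjugates by Frobenius are retractions $\mathbb A^{1/p^{j+1}}\to\mathbb A^{1/p^j}$, and their composites define an $\mathbb A$-linear, $(G\times K)$-equivariant retraction
$$\mathbf e\colon\mathbb B\to\mathbb A .$$
The $j$-th conjugate introduces poles of order $O(p^{-j})$ along $u_1=0$. Hence $\mathbf e(R^{\rm perf})\subset u_1^{-c}R$ for some $c$.

Let $R_\infty$ be the $\mathfrak m$-adic completion of $\bigcup R_m$. Since $x_m(w)\equiv x_{m+1}(w)^q$ mod $\mathfrak m$, there are elements
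$$\tau(w)=\lim_mx_m(w)^{q^m}\in R_\infty,\qquad\tau(w)\equiv x_m(w)^{q^m}\bmod\mathfrak m^{q^m}.$$
Write $\tau_i$ and $x_{m,i}$ for the values on the standard basis of $T$. The next lemma is a version of a result of Weinstein [24].

**Lemma 1.2.** *$R_\infty=k[[\tau_1^{1/p^\infty},\dots,\tau_d^{1/p^\infty}]]$, and $\mathfrak m\subset(\tau_1^{1/q},\dots,\tau_d^{1/q})$.*

*Proof.* Let $\mathfrak n$ be the maximal ideal of $R_1$. Since $R\subset R_1^p$, we have $\mathfrak m\subset\mathfrak n^2$. Thus $\tau_i^{1/q}\equiv x_{1,i}\equiv x_{m,i}^{q^{m-1}}$ modulo $\mathfrak n^2$, and $x_{m,i}\equiv\tau_i^{1/q^m}$ modulo $\mathfrak n$. It follows that $R_\infty/\mathfrak n=k[\tau_i^{1/p^\infty}]/(\tau_i^{1/q})$. Each $R_m$ is flat over $R_1$, so the evident map is an isomorphism on $\mathfrak n$-adic associated graded rings. ∎

So $R_\infty$ is the ring of functions on $\widetilde{\mathbb H}^d$, where $\widetilde{\mathbb H}$ is the universal cover of $\mathbb H$, and $G$ acts diagonally. The function $\tau$ extends to a linear map from $V$ to the points of $\widetilde{\mathbb H}$, with $\tau(pw)=\tau(w)^q$. The group $GL(V)$ acts $k$-linearly by $g\tau(w)=\tau(gw)$. If $gT\subset T$ has index $\delta$, put $\phi_g(f)=(gf)^{1/\delta}$. This commutes with $G$, and $\phi_p$ is the $p$-th power map.

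**Lemma 1.3.** *$\phi_g$ induces an automorphism of $\mathbb B$, and $\phi_g(\mathbb A)\subset\mathbb A$.*

*Proof.* Choose $m$ with $p^mT\subset gT$. The polynomial
$$\prod_{w\in gT/p^mT}(x^{p^m}-x_m(w)^{p^m})$$
has coefficients in $R_m'$. It defines a finite flat subgroup $J\subset\mathbb G$ of order $q^m/\delta$, since it does so over $A_m$. The quotient $\mathbb G/J$ is a deformation of $\mathbb H$. It is classified by a map $\phi\colon R\to R_m'$, which we may take to be $c\mapsto c^{1/\delta}$ on $k$ because $\mathbb H$ is defined over $\mathbb F_p$. The isogeny $\beta\colon F\to\phi_*F$ is a power series in $x^{p^m}$ over $R_m'$, and it reduces to $x^{q^m/\delta}$ over $k$.

The points $\beta(x_{m+b}(gw))$ satisfy (1.1) at level $b$ for $\phi_*F$, as one checks after inverting $u_1$. So $\phi$ extends to maps $R_b\to R_{m+b}$, and the form of $\beta$ shows that they carry $R_b'$ into $R_{m+b}'$. In the limit $\phi\tau(w)=\tau(gw)^{1/\delta}$, so $\phi=\phi_g$. Also $\phi(u_1)$ is invertible in $A_m$, where $\mathbb G/J$ is ordinary. Finally, $\phi_g\phi_{p^mg^{-1}}$ is a power of Frobenius, which is bijective on $\mathbb B$. ∎

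## 2. Valuations and the building

Let $\mathcal Y$ be the set of valuations $\nu\colon\mathbb B\to\mathbb R\cup\{\infty\}$ which are nonnegative on $R$ and positive on $\mathfrak m$. Each extends to $R_\infty$, and we put $\lambda_\nu(w)=\nu(\tau(w))$. Then
$$\lambda_\nu(w+w')\ge\min(\lambda_\nu(w),\lambda_\nu(w')),\qquad\lambda_\nu(pw)=q\lambda_\nu(w).$$
For $0\ne w\in T/pT$ let $z_w=x_1(w)^p\in R_1'$. By (1.1), $u_1$ is a unit times $\prod z_w$. Give $T$ Haar measure one.

**Lemma 2.1.** *Let $\nu\in\mathcal Y$.*

1. *$\lambda_\nu$ is finite on $V-0$, so that $\lambda_\nu^{-1/n}$ is a norm.*
2. *$\nu(z_w)=\int_{w+pT}\lambda_\nu$, and hence $\nu(u_1)=\int_{T-pT}\lambda_\nu$.*
3. *The $K$-orbit of $\lambda_\nu$ is determined by the function $\rho\mapsto\min_{1\le i\le n}(\nu(u_i)+p^i\rho)$ of $\rho>0$, where $u_n=1$.*

*Proof.* Let $w\in T-pT$. Then $x_m(w)$ divides a power of $u_1$, and $\nu(x_{m+1}(w))\le\nu(x_m(w))/p$. The congruence for $\tau(w)$ therefore gives $\lambda_\nu(w)=q^m\nu(x_m(w))<\infty$ for all such $w$, once $m$ is large. This proves (1).

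Evaluating (1.1), at level $m-1$, on $x_m(w)$ gives
$$\nu(x_1(w))=p^{m-1}\sum_{w'\in(w+pT)/p^mT}\nu(x_m(w')).$$
Taking $m$ large proves (2).

The function in (3) is the valuation polygon of $[p]$. It determines the polygons of all $[p^m]$, hence the multisets $\{\nu(x_m(w))\}$, and hence the measure of $\{w\in T:\lambda_\nu(w)\ge y\}$ for every $y$. Now $T$ has a basis which is orthogonal for our norm. If $\lambda_1,\dots,\lambda_d$ are the values of $\lambda_\nu$ on it, the measure drops by a factor $p$ at each $q^j\lambda_i$, $j\ge0$, counted with multiplicity. This determines the $\lambda_i$. ∎

The letters $\kappa,\kappa'$ will denote rational numbers in $[q/p,q)$. For a lattice $L\subset V$, put
$$\mathcal Y_L^\kappa=\{\nu:\lambda_\nu(w)\le\kappa\lambda_\nu(w')\text{ for all }w,w'\in L-pL\}.$$
This set is $G$-stable and depends only on the homothety class of $L$. It suffices to impose the inequalities on representatives of $L/pL$. When they hold, $L$ is a ball for $\lambda_\nu$, and $\lambda_\nu$ is constant on each nonzero coset of $pL$ in $L$.

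Balls are nested, so the classes $L$ with $\nu\in\mathcal Y_L^\kappa$ form a simplex in the building of $GL(V)$. (For $n=2$ the building is a point.) This simplex is nonempty, even if we require strict inequalities: $\log_p\lambda_\nu$ takes at most $d$ values modulo $n$, so there is a gap of length at least $n/d>1$.

For a simplex $\sigma$, put $\mathcal Y_\sigma^\kappa=\bigcap_{L\in\sigma}\mathcal Y_L^\kappa$, and let $K_\sigma$ be its stabilizer in $K$. Since $K$ preserves the types of vertices, $K_\sigma$ fixes each lattice of $\sigma$. For the same reason, the translates of $\mathcal Y_\sigma^\kappa$ by the cosets in $K/K_\sigma$ are pairwise disjoint.

For each $\sigma$ choose one of its vertices, and represent it by a lattice $gT\subset T$ not contained in $pT$. Write $\phi=\phi_g$ and $\sigma_0=g^{-1}\sigma$. Then $\sigma_0$ has $T$ as a vertex, so there are only finitely many possibilities for it. For $\nu'=\nu\circ\phi$ we have $\lambda_{\nu'}(w)=\delta^{-1}\lambda_\nu(gw)$. Hence $\nu\mapsto\nu'$ is a bijection $\mathcal Y_\sigma^\kappa\to\mathcal Y_{\sigma_0}^\kappa$.

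**Lemma 2.2.** *There are numbers $\xi_w\in[0,1]$, indexed by $0\ne w\in T/pT$ and invariant under $g^{-1}K_\sigma g$, such that for all $\nu\in\mathcal Y_\sigma^\kappa$*
$$\nu(u_1)=\sum\xi_w\nu'(z_w),\qquad\nu(u_1)\le\nu'(u_1)\le q^2\nu(u_1).$$

*Proof.* Let $\|\cdot\|$ be the standard norm, with unit ball $T$. The measure $\|w\|\lambda_\nu(w)\,dw$ is invariant under multiplication by $p$, because $p^{-1}\cdot q\cdot p^{-d}=1$. Both $T-pT$ and $gT-pgT$ are fundamental domains. So
$$\nu(u_1)=\int_{gT-pgT}\|w\|\lambda_\nu(w)\,dw=\int_{T-pT}\|gw\|\lambda_{\nu'}(w)\,dw .$$
As $\lambda_{\nu'}$ is constant on $w+pT$, we may take $\xi_w$ to be the average of $\|gw'\|$ over $w'\in w+pT$. Since $gT\not\subset pT$, some $\xi_w$ equals $1$. The inequalities follow, since $\nu'(u_1)=\sum\nu'(z_w)$ has fewer than $q$ terms, any two of which have ratio less than $q$. ∎

For $j\ge1$ let $\mathcal Y(j)=\{\nu:\nu(u_i)\ge\nu(u_1)/j\text{ for all }i\}$. By Lemmas 1.2 and 2.1, $\mathcal Y_T^\kappa\subset\mathcal Y(q^2)$, and each $\mathcal Y_\sigma^\kappa$ lies in some $\mathcal Y(j)$. If $U$ is one of these sets, or an intersection of them, put
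$$\nu_U(f)=\inf_{\nu\in U}\frac{\nu(f)}{\nu(u_1)},\qquad W_U(\alpha,\beta)=\frac{\{f\in\mathbb B:\nu_U(f)>\alpha\}}{\{f\in\mathbb B:\nu_U(f)>\beta\}} .$$
This is a discrete module for $G$ and for the stabilizer of $U$ in $K$. For $U=\mathcal Y_\sigma^\kappa$ we write $W_\sigma^\kappa(\alpha,\beta)$.

**Lemma 2.3.**

1. *If $\Gamma\subset K$ is an open subgroup preserving $U$, then $W_U(\alpha,\beta)$ is $\Gamma$-acyclic, and its invariants are obtained by replacing $\mathbb B$ with $\mathbb B^\Gamma$.*
2. *For each $j$ there is a finite $K$-stable subcomplex $\Sigma$ of the building such that $W_{\mathcal Y(j)}(\alpha,\beta)$ is resolved by the Čech complex with terms $W_{\mathcal Y(j)\cap\mathcal Y_\sigma^{q/p}}(\alpha,\beta)$, $\sigma\in\Sigma$.*

*Proof.* (1) If $\Gamma'\subset\Gamma$ is open and normal, the Galois extension $\mathbb B^{\Gamma'}/\mathbb B^\Gamma$ has an element $y$ of trace one. So does $y^{1/p^i}$, and $\nu_U(y^{1/p^i})\to0$. The usual contracting homotopy, made from $y^{1/p^i}$ with $i$ large, shows that $\{\nu_U>\alpha\}$ has no higher cohomology.

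(2) The completion of $\mathbb B$ for $\nu_{\mathcal Y(j)}$ is a perfectoid algebra over $k((u_1^{1/p^\infty}))$. The sets $\mathcal Y_L^{q/p}$ define rational subsets of its adic spectrum. They are given by inequalities between units, so $\mathbb B$ is dense in their rings of functions. They cover, since every rank one point satisfies one set of inequalities strictly. Take a finite subcover, and let $\Sigma$ be the full subcomplex on the $K$-orbits of its vertices. The Čech complex of $\mathcal O^+$ is almost exact [19, Theorem 6.3], so that of the sheaf defined by a strict inequality is exact. ∎

For $b\ge1$ put $K_{g,b}=K_b\cap gK_bg^{-1}$. This is an open normal subgroup of $K_\sigma$.

**Lemma 2.4.** *There is a constant $c_b$, independent of $\sigma$ and $\kappa$, such that for $U=\mathcal Y_\sigma^\kappa$ and $f\in\mathbb B^{K_{g,b}}$,*
$$\nu_U(\mathbf ef)\ge\nu_U(f)-c_b .$$

*Proof.* The derivations $\partial_i=\partial/\partial u_i$ extend to $\mathbb A$. We first show that
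$$\nu_U(\partial_if)\ge\nu_U(f)-2\qquad(f\in\mathbb A^{K_\sigma}).\tag{2.5}$$
Realize $\nu\in U$ by a map $x$ from $\mathbb B$ to a complete algebraically closed field $\Omega$. Deform $x|_A$ to a map $A\to\Omega\langle\zeta\rangle$ by replacing $x(u_i)$ with $x(u_i)+x(u_1)^2\zeta$. The valuation of $u_1$ and the function in Lemma 2.1(3) are constant on this disc. So over every point of the disc there is a point of $U$.

For large $m$, the translates of $U$ therefore divide the finite étale cover of the disc defined by $A_m$ into finitely many disjoint affinoid subdomains. These are open and closed, so the cover reduces from $K/K_m$ to $K_\sigma/K_m$. We obtain a map $\mathbb A^{K_\sigma}\to\Omega\langle\zeta\rangle$ which is $x$ at $\zeta=0$, and all of whose specializations come from $U$. The image of $f$ has Gauss valuation at least $\nu_U(f)\nu(u_1)$, and its coefficient of $\zeta$ is $x(u_1^2\partial_if)$. This proves (2.5).

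Write $f\in\mathbb A^{K_\sigma}$ as $\sum f_I^pu^I$, with $I\in\{0,\dots,p-1\}^d$. Then
$$f_I^p=\pm\,\partial_1^{p-1}\cdots\partial_d^{p-1}\big((u_1\cdots u_d)^{p-1}u^{-I}f\big),\qquad\psi(f^{1/p})=\sum f_I\,\psi(u^{I/p}).$$
By (2.5), $\psi$ lowers $\nu_U$ on $(\mathbb A^{K_\sigma})^{1/p}$ by at most a constant $c$. Its $j$-th conjugate lowers it by at most $c/p^j$. Thus $\mathbf e$ lowers it on $\mathbb B^{K_\sigma}$ by at most $2c$.

Finally, let $y_i$ be an $R$-basis of $R_b'$, and let $y_i^*\in A_b$ be the dual basis for the trace form. For $\gamma\in K$, the sum $\sum\gamma(y_i^*)y_i$ is $1$ if $\gamma\in K_b$ and $0$ otherwise. So for $f\in\mathbb B^{K_{g,b}}$,
$$f=\sum_{i,j}\operatorname{Tr}_{K_\sigma/K_{g,b}}\big(f\,y_i^*\,\phi(y_j^*)\big)\,y_i\,\phi(y_j).$$
The elements $y_i\phi(y_j)$ are integral over $R$, and they lie in $\mathbb A$ by Lemma 1.3. By Lemma 2.2, $\nu_U(y_i^*\phi(y_j^*))$ is bounded below in terms of $b$ alone. The lemma follows because $\mathbf e$ is $\mathbb A$-linear. ∎

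## 3. A finiteness result

We use the following theorem of Scholze. Let $X\subset X'$ be quasicompact open subsets of a smooth, partially proper rigid space over $\mathbb C_p$, and suppose that $X'$ contains the closure of $X$. Then the image of
$$H^i_{\text{ét}}(X',\mathcal O^+/p)\to H^i_{\text{ét}}(X,\mathcal O^+/p)$$
is almost finitely generated over $\mathcal O_{\mathbb C_p}$. For small affinoids this is [20, Lemma 5.6]. One passes to the general case by applying [20, Lemma 5.4] to the Čech spectral sequences of nested covers, as in [21, §3]. That lemma says that, in a long enough chain of maps of spectral sequences, almost finite generation of images passes to the abutment.

**Proposition 3.1.** *Let $\sigma$ have $T$ as a vertex, and let $\kappa<\kappa'$, $\alpha'<\alpha$ and $\beta'<\beta$. Then the map*
$$H^*(G,W_\sigma^{\kappa'}(\alpha,\beta))\to H^*(G,W_\sigma^\kappa(\alpha',\beta'))$$
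*has finite image.*

*Proof.* Choose rational numbers $\alpha_1\in(\alpha',\alpha)$ and $\beta_1\in(\beta',\beta)$ with $\alpha_1<\beta_1$. Choose $\pi\in\mathbb C_p^\flat$ with $\pi^{\beta_1-\alpha_1}=p^\flat$, and normalize valuations by $\nu(\pi)=1$. Let $\eta>0$ be small. Define $G$-stable affinoid perfectoid subsets $Z\subset Z'$ of $\widetilde{\mathbb H}^d_{\mathbb C_p}$ as follows:

- $Z$ is given by the inequalities of $\mathcal Y_\sigma^\kappa$ together with $\nu(u_1)=1$;
- $Z'$ is given by those of $\mathcal Y_\sigma^{\kappa'}$ together with $|\nu(u_1)-1|\le\eta$.

We claim that
$$H^i(G,\mathcal O^+(Z')/p)\to H^i(G,\mathcal O^+(Z)/p)\tag{3.2}$$
has almost finitely generated image.

The space $\widetilde{\mathbb H}$ represents sections of the stable bundle $\mathcal O(1/n)$ on the Fargues–Fontaine curve [9, §II.2]. Fix a generator $\mathbf t$ of the Tate module of $\mu_{p^\infty}$, viewed as a section of $\mathcal O(1)=\det\mathcal O(1/n)$. Put
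$$\mathcal M=\{(w_1,\dots,w_n)\in\widetilde{\mathbb H}^n_{\mathbb C_p}:\det(w_1,\dots,w_n)\in\mathbb Q_p^\times\mathbf t\}.$$
By [22, Theorems 6.4.1 and 7.2.3], $\mathcal M$ is the limit of the Lubin–Tate tower and also of the Drinfeld tower. In particular, it is a pro-étale $G$-torsor over a smooth, partially proper rigid space $\mathcal M/G$.

At a point of $Z'$, the sections $w_1,\dots,w_d$ are linearly independent over $\mathbb Q_p$, by Lemma 2.1(1). The saturation of their span has degree at most $0$ by stability, and it is generically generated by sections. It is therefore trivial, of rank $d$. So they span a subbundle $\mathcal O^d$ with quotient $\mathcal O(1)$. Since $H^0(\mathcal O)=\mathbb Q_p$ and $H^1(\mathcal O)$ vanishes pro-étale locally [9, Proposition II.2.5], forgetting $w_n$ exhibits the part of $\mathcal M$ over $Z'$ as a torsor under $V\rtimes\mathbb Q_p^\times$.

Now impose the $G$-invariant conditions
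$$\det\in\mathbb Z_p^\times\mathbf t,\qquad\nu(\tau(w_n))\ge q^{-j}\min_{i\le d}\nu(\tau(w_i)).$$
For large $j$ they can be met over every point of the quasicompact space $Z'$. Since $T$ is a ball throughout $Z'$, they define a reduction $\widetilde Z'$ of the torsor to the compact open subgroup $Q=p^{-j}T\rtimes\mathbb Z_p^\times$. Such a reduction is open and closed in the torsor.

Interpolate between $Z'$ and $Z$ by a long chain of affinoids $Z_l$ of the same kind, each containing the closure of the next. The quasicompact open subsets $X_l=\widetilde Z_l/G$ of $\mathcal M/G$ are nested in the same way, and $[Z_l/G]=[X_l/Q]$. So, in the almost category, there are spectral sequences
$$H^a(Q,H^b_{\text{ét}}(X_l,\mathcal O^+/p))\Rightarrow H^{a+b}(G,\mathcal O^+(Z_l)/p).$$
The trivial module has a resolution by finitely generated free $\mathbb F_p[[Q]]$-modules. Hence $H^a(Q,-)$ preserves almost finite generation, and Scholze's theorem and lemma give the claim.

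Let $I$ be the image in the proposition, and write $\mathcal O=\mathcal O_{\mathbb C_p^\flat}$. For small $\eta$, the module $W_\sigma^{\kappa'}(\alpha,\beta)$ maps to $\pi^{\alpha_1}\mathcal O^{\flat+}(Z')/\pi^{\beta_1}$. By (3.2), the $\mathcal O$-linear map
$$H^i(G,W_\sigma^{\kappa'}(\alpha,\beta))\otimes_k\mathcal O\to H^i(G,\pi^{\alpha_1}\mathcal O^{\flat+}(Z)/\pi^{\beta_1})\tag{3.3}$$
has almost finitely generated image.

The ring $\mathcal O^\flat(Z)$ is the completion of $\mathbb B\otimes_k\mathbb C_p^\flat$ for the tensor product of $\nu_{\mathcal Y_\sigma^\kappa}$ with the valuation of $\mathbb C_p^\flat$. Indeed, both factors are perfect, so the tensor product norm is power multiplicative. Choose a rational $\eta'$ with $0<\eta'<\min(\alpha_1-\alpha',\beta_1-\beta')$. Every $k$-linear form $\chi$ on $\mathbb C_p^\flat$ which vanishes on $\pi^{\eta'}\mathcal O$ then gives an equivariant map
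$$1\otimes\chi\colon\pi^{\alpha_1}\mathcal O^{\flat+}(Z)/\pi^{\beta_1}\to W_\sigma^\kappa(\alpha',\beta').$$
Applying all of these, we see that the kernel of (3.3) maps to zero in $I\otimes_k\mathcal O/\pi^{\eta'}$. So $I\otimes_k\mathcal O/\pi^{\eta'}$ is almost finitely generated in each degree, and $I$ is finite. ∎

**Corollary 3.4.** *In the same situation, there is a finite $(G\times K_\sigma)$-submodule $D\subset W_\sigma^\kappa(\alpha',\beta')$ with the following property. For every closed subgroup $\Gamma\subset K_\sigma$ and every $i\le n^2$, the image of $H^i(G\times\Gamma,W_\sigma^{\kappa'}(\alpha,\beta))$ in $H^i(G\times\Gamma,W_\sigma^\kappa(\alpha',\beta'))$ is contained in the image of $H^i(G\times\Gamma,D)$.*

*Proof.* Factor the map as $W_0\to\cdots\to W_{n^2+1}$, with each step as in the proposition. Put $D_0=0$, and suppose that a finite submodule $D_l\subset W_l$ has been chosen. Since $H^*(G,D_l)$ is finite, the image of $H^*(G,W_l)$ has finite index in $H^*(G,W_l/D_l)$. Thus the latter has finite image in $H^*(G,W_{l+1}/\operatorname{im}D_l)$. As $W_{l+1}$ is a union of finite submodules, this image dies in $H^*(G,W_{l+1}/D_{l+1})$ for some finite $D_{l+1}\supset\operatorname{im}D_l$.

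The maps $W_l/D_l\to W_{l+1}/D_{l+1}$ vanish on the terms $H^a(\Gamma,H^b(G,-))$ of the Hochschild–Serre spectral sequence. Their composite therefore vanishes on $H^i(G\times\Gamma,-)$. Take $D=D_{n^2+1}$. ∎

## 4. The cohomology of the cokernel of Frobenius

Put $s=n^2+1$, and let $\epsilon$ be a negative power of $p$ with $12\epsilon\le(pq^2)^{-s}$. We now fix $G$ so small that
$$\nu_{\mathcal Y(q^2)}(\gamma z_w/z_w-1)>1/\epsilon\qquad\text{for all }\gamma\in G\text{ and all }w .$$
This is possible because $G$ acts continuously on $R_1$.

Let $M$ be a finitely generated $R$-module with semilinear $G$-action. (The action is automatically continuous, since $G$ is a finitely generated pro-$p$ group.) Call $M$ *bounded in degree $i$* if one power of $v_1$ kills $H^i(G,M\otimes\omega^{(p-1)t})$ for all $t\in\mathbb Z$. Call it *bounded* if this holds for all $i$.

These properties depend only on $M[u_1^{-1}]$, so we apply them to equivariant $A$-modules which have a stable lattice. Bounded modules are closed under summands and extensions. If $M$ has no $u_1$-torsion, boundedness says that there is an $N$ for which all the maps $H^i(G,u_1^tM)\to H^i(G,u_1^{t-N}M)$ are zero.

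Fix $a\ge1$, and put $\Gamma_\sigma=K_a\cap K_\sigma$.

**Proposition 4.1.** *Let $\kappa<\kappa'$, and let $\ell$ be a sufficiently large power of $p$. Then, for every simplex $\sigma$ and every real number $t$, the operator $1-\mathbf e$ induces the zero map*
$$H^*\big(G,W_\sigma^{\kappa'}(t,t+q^2\ell)^{\Gamma_\sigma}\big)\to H^*\big(G,W_\sigma^\kappa(t-3q^2\epsilon\ell,t+\ell/2)^{\Gamma_\sigma}\big).$$

*Proof.* For each of the finitely many $\sigma_0$, apply Corollary 3.4 to
$$W_{\sigma_0}^{\kappa'}(0,1)\to W_{\sigma_0}^\kappa(-\epsilon,1-\epsilon).$$
Choose $b\ge\max(a,2)$ so that all elements of the resulting finite modules $D$ have representatives in $A_b^{1/p^b}$. We require that $\ell\ge p^b$ and that $\epsilon\ell\ge\max(1,c_{b+n^2})$. Raising to the $\ell$-th power shows that the conclusion of Corollary 3.4 also holds for
$$W_{\sigma_0}^{\kappa'}(0,\ell)\to W_{\sigma_0}^\kappa(-\epsilon\ell,(1-\epsilon)\ell),$$
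with a module $D^\ell$ whose elements have representatives in $A_b$.

Given $\sigma$ and $t$, take $\xi_w$ from Lemma 2.2 and put
$$h=\prod_wz_w^{\epsilon\ell\lfloor t\xi_w/\epsilon\ell\rfloor}\in A_1^\times,\qquad\theta(f)=\phi(hf).$$
The map $\theta$ is an additive bijection of $\mathbb B$ which carries $\mathbb A$ into $\mathbb A$. For $\nu\in\mathcal Y_\sigma^{\kappa'}$, Lemma 2.2 gives
$$\frac{\nu(\theta f)}{\nu(u_1)}=t+\rho\Big(\frac{\nu'(f)}{\nu'(u_1)}-\eta\Big),$$
where $1\le\rho\le q^2$ and $0\le\eta\le\epsilon\ell$ depend only on $\nu$. We therefore have maps
$$W_\sigma^{\kappa'}(t,t+q^2\ell)\xrightarrow{\theta^{-1}}W_{\sigma_0}^{\kappa'}(0,\ell)\to W_{\sigma_0}^\kappa(-\epsilon\ell,(1-\epsilon)\ell)\xrightarrow{\ \theta\ }W',$$
where $W'=W_\sigma^\kappa(t-2q^2\epsilon\ell,\,t+(1-2\epsilon)\ell)$. Their composite is the natural map.

These maps commute with $G$. Indeed, $h$ is the $\epsilon\ell$-th power of a monomial in the $z_w$, so $\nu_{\mathcal Y(q^2)}(\gamma h/h-1)>\ell$ for $\gamma\in G$. They also commute with $\Gamma_\sigma$, acting on the middle terms through $g^{-1}\Gamma_\sigma g$, because this group fixes $h$.

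Let $x$ be a class of degree $i\le n^2$ in the source of the map in the proposition. Its image in $H^i(G\times\Gamma_\sigma,W')$ comes from a class $y\in H^i(G\times\Gamma_\sigma,\theta D^\ell)$. The elements of $\theta D^\ell$ have representatives in $\mathbb A^{K_{g,b}}$.

For $b'\ge b$, the group $K_{g,b'}$ is $1+p^{b'}\Lambda$, where $\Lambda=\operatorname{End}(T)\cap\operatorname{End}(gT)$. It is uniform, with Frattini subgroup $K_{g,b'+1}$, and its mod $p$ cohomology is generated in degree one [14]. So restriction from $K_{g,b'}$ to $K_{g,b'+1}$ vanishes in positive degrees, with any trivial coefficients. Each such step raises the Hochschild–Serre filtration of $y$, until $y$ lies on the base of the spectral sequence. Thus $y$ is inflated from $G\times\Gamma_\sigma/K'$, where $K'=K_{g,b+n^2}$.

By Lemma 2.3(1), the inflation maps
$$H^i(G,W'^{\Gamma_\sigma})\to H^i(G\times\Gamma_\sigma/K',W'^{K'})\to H^i(G\times\Gamma_\sigma,W')$$
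are isomorphisms. So the image of $x$ in the middle group comes from $\theta D^\ell$. By Lemma 2.4, $1-\mathbf e$ defines an equivariant map
$$W'^{K'}\to W_\sigma^\kappa(t-3q^2\epsilon\ell,t+\ell/2)^{K'},$$
and this map kills $\theta D^\ell$. Applying Lemma 2.3(1) to its target completes the proof. ∎

**Theorem 4.2.** *For every $a\ge1$, the module $A_a^{1/p^a}/A_a$ is bounded.*

*Proof.* Let $P$ be this module, with the free lattice $M=R_a'\otimes_R(R^{1/p^a}/R)$. There are equivariant $A_a$-linear maps
$$\iota=1-\mathbf e\colon P\to\mathbb B^{K_a},\qquad\varrho\colon\mathbb B^{K_a}\to P,\quad\varrho(f)=\mathbf e(f^{p^a})^{1/p^a}.$$
They satisfy $\varrho\iota=1$ and $(1-\mathbf e)\iota=\iota$. Choose $c$ with $\nu(\iota M)>-c\,\nu(u_1)$ for all $\nu\in\mathcal Y$. Let $x\in H^i(G,u_1^tM)$. All constants below are independent of $x$, $t$ and $j$.

*Step 1.* Given $j$, take $\Sigma$ as in Lemma 2.3(2), ordering the vertices of each simplex by type. Let $\check C^\kappa(\alpha,\beta)$ be the $K_a$-invariants in the Čech complex with terms $W_\sigma^\kappa(\alpha,\beta)$, $\sigma\in\Sigma$. Its terms are sums of the modules $W_\sigma^\kappa(\alpha,\beta)^{\Gamma_\sigma}$. Choose $\kappa_0>\cdots>\kappa_s=q/p$ and a large power $\ell_0$ of $p$, and put
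$$\ell_{l+1}=\ell_l/pq^2,\qquad t_0=t-c,\qquad t_{l+1}=t_l-3q^2\epsilon\ell_l .$$
Since $t_{l+1}+q^2\ell_{l+1}\le t_l+\ell_l/2$, the operator $1-\mathbf e$ gives chain maps
$$\check C^{\kappa_l}(t_l,t_l+q^2\ell_l)\to\check C^{\kappa_{l+1}}(t_{l+1},t_{l+1}+q^2\ell_{l+1}).$$
By Proposition 4.1 they vanish on the $G$-cohomology of each term. The composite of all $s$ of them therefore vanishes on hypercohomology in degrees at most $n^2$. This composite takes the class $\iota x$ to $\iota x$.

Our choice of $\epsilon$ gives $t_s\ge t_0-6q^2\epsilon\ell_0$ and $t_s+q^2\ell_s\ge t_0+\ell_s/2$. Restrict to $\mathcal Y(j)$ and apply both parts of Lemma 2.3. We conclude that for any $c'$ there is an $N'$ such that
$$\iota x=0\quad\text{in}\quad H^i\big(G,W_{\mathcal Y(j)}(t-N',t+c')^{K_a}\big).\tag{4.3}$$

*Step 2.* On $A^{\rm perf}$, the function $\nu_{\mathcal Y(j)}$ is the monomial valuation with $u_1\mapsto1$ and $u_i\mapsto1/j$ for $i>1$. Let $O_j\subset A$ be the subring on which it is nonnegative. Take $f\in\mathbb B^{K_a}$, and use trace-dual bases of $A_a$ to write
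$$f=\sum f_{i,I}\,y_i\,u^I,\qquad f_{i,I}\in A,\quad I\in([0,1)\cap\mathbb Z[1/p])^d .$$
Then $\nu_{\mathcal Y(j)}(f_{i,I})\ge\nu_{\mathcal Y(j)}(f)-\text{const}$. The elements $\varrho(u^I)$ have bounded poles, because $\mathbf e(R^{\rm perf})$ does. Applying $\varrho$ to (4.3), with $c'$ large, we find an $N$ such that $x$ dies in
$$H^i(G,u_1^{t-N}O_jM/u_1^{t+1}O_jM).$$
A monomial in $O_j$ with a pole along $u_1=0$ has total degree at least $j-1$. Dividing by the elements of $\mathfrak m$-adic order at least $j-1$ thus gives an equivariant ring map $O_j\to R/\mathfrak m^{j-1}$. As $M$ is free, $x$ dies in the cohomology of $u_1^{t-N}M/u_1^{t+1}M$ modulo $\mathfrak m^{j-1}$, for every $j$. Cohomology commutes with inverse limits of finite modules, so $x$ dies in $H^i(G,u_1^{t-N}M/u_1^{t+1}M)$.

*Step 3.* The image of $x$ in $H^i(G,u_1^{t-N}M)$ therefore comes from $H^i(G,u_1^{t+1}M)$. Repeating the argument, it comes from $H^i(G,u_1^{t+l}M)$ for every $l$. Passing to the inverse limit once more shows that it is zero. ∎

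## 5. Modules with nonzero weights

Let $\mathbb G_0=\mu_{p^\infty}\times(\mathbb Q_p/\mathbb Z_p)^d$. Fix $a\ge1$, and let $B$ be the $A$-algebra which classifies isomorphisms $\mathbb G_0[p^a]\to\mathbb G[p^a]$. The diagonalizable group
$$\Delta=\operatorname{Hom}((\mathbb Z/p^a)^d,\mu_{p^a})$$
acts on $B$ and commutes with $G$, so $B=\bigoplus B_\chi$, summed over its characters. The ring $B_0$ is the Galois extension of $A$ which trivializes both $\mathbb G^0[p^a]$ and the étale quotient. Since $B$ is a $\Delta$-torsor over $B_0$, the $B_\chi$ are invertible $B_0$-modules, with $B_\chi\otimes B_{\chi'}=B_{\chi+\chi'}$. By Section 1, $B=B_0^{1/p^a}$.

We say that an equivariant $A$-module $P$ *has nonzero weights* if $P\otimes_AB_0$ is an equivariant $B_0$-summand of a finite sum of modules $B_\chi$ with $\chi\ne0$. This property is preserved by tensoring with $\omega$ or with $B_0/A$, since these become trivial over $B_0$.

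**Proposition 5.1.** *Modules with nonzero weights are bounded. They are closed under kernels and cokernels of equivariant maps.*

*Proof.* The elements $z_{cw}$, for $c\in\mathbb F_p^\times$, differ from $z_w$ by units. By Hensel's lemma, a constant multiple of $u_1$ therefore has a $(p-1)$-th root $y\in R_1'$. The $(p-1)$-th power of $yu^{-1}$ is invariant and $G$ is pro-$p$, so $yu^{-1}$ is invariant. Hence $\omega\otimes A_a\cong A_a$.

A composition series for the regular representation of $(\mathbb Z/p^a)^\times$ over $\mathbb F_p$ filters $B_0$, with quotients of the form $\omega^l\otimes A_a\cong A_a$. So
$$\bigoplus_{\chi\ne0}B_\chi\cong(A^{1/p^a}/A)\otimes_AB_0$$
is an iterated extension of copies of $A_a^{1/p^a}/A_a$. It is bounded by Theorem 4.2.

If $P$ has nonzero weights, consider the exact sequence
$$0\to P\to P\otimes B_0\to P\otimes(B_0/A)\to0 .$$
The middle term is bounded, and the last term has nonzero weights. By induction on $i$, all modules with nonzero weights are bounded in degree $i$.

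For $\chi\ne0$, the module $B_\chi$ is bounded and torsion free, so $B_\chi^G=0$. Thus $B^G=B_0^G$, and this ring is perfect because $B=B_0^{1/p^a}$. On each component of $B_0$, a nonzero element with all $p$-power roots has trivial divisor on the normalization of $R$. It is therefore a Teichmüller constant. So $B_0^G$ is a finite product of fields.

The equivariant $B_0$-linear maps $B_\chi\to B_{\chi'}$ are the elements of $B_{\chi'-\chi}^G$. A finite sum of modules $B_\chi$ thus has a semisimple endomorphism ring, and maps between its summands have split kernels and images. The second assertion follows, as $B_0$ is flat over $A$. ∎

**Corollary 5.2.** *There is an integer $N$ with the following property. For all $i$ and $t$, the kernel of Frobenius*
$$H^i(G_n,\pi_tE/p)\to H^i(G_n,\pi_{pt}E/p)$$
*($t$ even) is killed by $v_1^N$, and $v_1^{pN}$ times any class in the target is in the image of Frobenius.*

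*Proof.* Take $a=1$. The modules $(A^{1/p}/A)\otimes\omega^l$ have nonzero weights. So one power of $v_1$ kills $H^*(G,(R^{1/p}/R)\otimes\omega^l)$ for all $l$. The Hochschild–Serre spectral sequence for $G\subset G_n$ has at most $n^2+1$ rows, so the same is true for $G_n$. Now use the long exact sequence, identifying $R^{1/p}\otimes\omega^l$ with $\omega^{pl}$ by the $p$-th power map. ∎

## 6. The groups $\pi_*(\Phi S^r\wedge M(p))$

Fix $m\ge1$. For a one-dimensional $p$-divisible group $\mathbb J$, consider the scheme of flags of subgroups
$$0=J_0\subset J_1\subset\cdots\subset J_l\subset\mathbb J,\qquad |J_i|=p^i .$$
Let $\mathcal C^l(\mathbb J)$ be the module of sections of $\operatorname{Lie}(\mathbb J/J_l)^{\otimes m}$ over this scheme, modulo the sections pulled back from schemes of flags in which one $J_i$, $0<i<l$, is omitted. Up to sign, the differential $\mathcal C^l\to\mathcal C^{l+1}$ pulls back a section by forgetting $J_{l+1}$, and then applies the derivative of $\mathbb J/J_l\to\mathbb J/J_{l+1}$. The complex commutes with base change.

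For the universal deformation over $\pi_0E$, this is Rezk's Koszul complex computing $\operatorname{Ext}(\omega^m,\mathrm{nul})$ over the ring of power operations (see Rezk [18, §§2.13, 7] and Zhu [25, §§2, 4]). Its terms are finite free, and they vanish for $l>n$.

We use the following theorem of Behrens and Rezk [2, Theorem 9.1]. The Goodwillie tower gives $\Phi S^{2m+1}$ a finite filtration, with layers indexed by $0\le l\le n$. The completed $E$-homology of the $l$-th layer is a suspension of $\mathcal C^l\otimes E_*$, and the attaching maps induce the Koszul differential. The identification is made using the commutative ring structure of $E$, so it respects the action of $G_n$.

**Lemma 6.1.** *The cohomology of $\mathcal C(\mathbb G)\otimes_RA$ has nonzero weights, with $a=n+1$.*

*Proof.* The complex depends only on $\mathbb G[p^a]$. Trivializing this group over $B$ and taking $\Delta$-invariants gives an isomorphism of equivariant complexes
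$$\mathcal C(\mathbb G)\otimes_RB_0\cong\bigoplus_\chi\mathcal C(\mathbb G_0)_{-\chi}\otimes_{\mathbb F_p}B_\chi .$$
We must show that $\mathcal C(\mathbb G_0)^\Delta$ is acyclic.

Over a connected $\mathbb F_p$-scheme, a finite subgroup of $\mathbb G_0$ has multiplicative part $\mu_{p^j}$ and étale image a finite subgroup $L\subset(\mathbb Q_p/\mathbb Z_p)^d$. Modulo $\mu_{p^j}$, it is the graph of a homomorphism $L\to\mu_{p^\infty}/\mu_{p^j}$. Let $\mathcal P$ be the modular lattice of pairs $(j,L)$. The components of the flag schemes are indexed by chains in $\mathcal P$, and each has a single point, the split flag. Each step of a flag is either multiplicative or étale. The Lie algebras are canonically trivial, and the derivative of a step is $0$ in the multiplicative case and $1$ in the étale case.

Repeating the definition of $\mathcal C$ with locally constant functions gives a complex $\mathcal C_{\rm red}$. The map $\mathcal C_{\rm red}\to\mathcal C(\mathbb G_0)^\Delta$ is injective, since evaluation at the split flags is a retraction. We claim that it is surjective.

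Consider a component on which a multiplicative step $J_{i-1}\subset J_i$ is followed by an étale step. Then $J_i=J_{i-1}+J_{i+1}^0$. So forgetting $J_i$ maps this component isomorphically onto a component of the scheme of shorter flags. Exactly one other component lies over the same one, namely that with the two steps in the opposite order. The relations therefore express every function on the first component in terms of functions on the second.

It follows that $\mathcal C^l(\mathbb G_0)$ is a quotient of the functions on those components where all étale steps come first. Such a component is $\operatorname{Hom}(L,\mu_{p^\infty})$ for some $L$. The group $\Delta$ acts transitively on it, so its invariant functions are constant. Since $\Delta$ is linearly reductive, the claim follows.

It remains to treat $\mathcal C_{\rm red}$. Let $\mathcal F$ be the functor on $\mathcal P$ with all values $\mathbb F_p$, whose maps are the identity when $j$ is unchanged and zero otherwise. Consider the normalized cochain complex computing the fibre of
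$$\mathcal F(0)\to\operatorname{holim}_{\mathcal P-0}\mathcal F .$$
It has a complete filtration by the rank of the last term of a chain. The quotients are the reduced cochains of the open intervals $(0,x)$. Intervals in a modular lattice are Cohen–Macaulay [3], so these have cohomology only in the top degree. Hence the complex is quasi-isomorphic to $\mathcal C_{\rm red}$.

Choose an étale atom $z\in\mathcal P$, which exists since $d\ge1$. The map $x\mapsto x\vee z$ from $\mathcal P-0$ to $\mathcal P_{\ge z}$ is left adjoint to the inclusion, and $\mathcal F(x)\to\mathcal F(x\vee z)$ is always an isomorphism. So the homotopy limit is $\mathcal F(z)=\mathcal F(0)$, and the fibre is zero. ∎

**Theorem 6.2.** *Let $p$ be any prime, and let $n\ge2$ and $r\ge1$. Then $L_{K(n)}\Phi_nS^r$ has a $v_1$-exponent. More generally, if $Y$ is a finite type one spectrum with $v_1$ self-map $v$, then some power of $v$ annihilates $\pi_*(L_{K(n)}\Phi_nS^r\wedge Y)$.*

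*Proof.* We begin with $X=\Phi S^{2m+1}\wedge M(p)$, where $m\ge1$. The Goodwillie filtration gives an equivariant spectral sequence converging to the completed $E$-homology $E_*^\vee X$. Its first page is $\mathcal C(\mathbb G)\otimes E_*$, on which $v$ acts as a positive power of $v_1$. Invert $u_1$. By Lemma 6.1 the second page has nonzero weights, and by Proposition 5.1 so do all later pages.

Thus $E_*^\vee X$ has a finite filtration whose quotients are bounded in each internal degree. Multiplication by powers of $\omega^{p-1}$ leaves only finitely many internal degrees to consider. So one power of $v$ kills $H^*(G,E_*^\vee X)$. By the Hochschild–Serre spectral sequence, some power $v^N$ kills $H^*(G_n,E_*^\vee X)$.

Since $E_*^\vee X$ is finitely generated, $X$ is $K(n)$-locally dualizable [13, Theorem 8.6]. The descent spectral sequence
$$H^*(G_n,E_*^\vee X)\Rightarrow\pi_*X$$
converges strongly and has a horizontal vanishing line at a finite page (see Devinatz and Hopkins [6] and Mathew [15, §§4, 10]). The map $v^N$ raises its filtration, so a power of $v^N$ kills $\pi_*X$.

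We have $\Phi S^1\simeq*$. Spectra with a $v_1$-exponent form a thick subcategory, and $\Phi$ preserves fibre sequences. The even spheres are therefore covered by the $p$-local fibrations
$$S^{2m-1}\to\Omega S^{2m}\to\Omega S^{4m-1}.$$

Finally, $v_1$ self-maps are unique and natural after iteration [11]. So the finite torsion spectra $Y$ for which the last assertion holds form a thick subcategory. It contains $M(p)$, and hence all of them. ∎

## 7. Some remarks on exponents

**Corollary 7.1.** *Let $n\ge2$, and let $X$ be built from spheres by finitely many fibrations and loop space constructions; for example, $X$ may be $SU(m)$, $Sp(m)$ or $SO(m)$. Then $\Phi X$ has a $v_1$-exponent. In particular $L_{K(1)}\Phi X\simeq*$.*

*Proof.* The first statement follows from Theorem 6.2, since $\Phi$ preserves fibre sequences. It implies that $v^{-1}\pi_*(\Phi X\wedge M(p))=0$, which gives the second. ∎

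**Remark 7.2.** The argument gives no numerical value for the exponent. The level $b$ in Proposition 4.1 comes from the finite modules of Corollary 3.4, and we have not estimated it. In particular, we do not recover Wang's value $2$ for $S^3$.

**Remark 7.3.** We make no assertion about $v_i$ for $i\ge2$. The retraction $\mathbf e$ and the weight decomposition of Section 5 both depend on $\mathbb G^0$ being multiplicative, and so are special to the height one stratum. The passage to homotopy groups uses descent from $E_n$. It therefore does not apply to the telescopic spectra $\Phi_nS^r$, and it leaves Hovey's question about the unlocalized homotopy groups unanswered.
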